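\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\HH{\mathcal{H}}
\newcommand\PP{\mathcal{P}}
\newcommand\GG{\mathcal{G}}
\newcommand\EE{\mathcal{E}}
\newcommand\eps{\varepsilon}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\dd{\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Approximation of harmonic functions\\ on almost every Riemannian manifold}
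\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a surface, the Bernstein--Walsh theorem expresses the rate of approximation by harmonic functions with prescribed poles in terms of harmonic continuation to the sublevel sets of a Green function. We prove that this theorem holds in every dimension $d\geq3$, for almost every smooth metric in any conformal class, provided that one uses the Green function of the nonlinear $d$-Laplacian. The corresponding statement in Euclidean space is false. For the same metrics we determine the optimal exponent in the propagation of smallness: it is given by the conformal capacitary potential. Both results follow from Carleman estimates with subexponential loss for $d$-harmonic weights.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{Keywords}: Harmonic functions, Bernstein--Walsh theorem, Carleman estimates, conformal capacity, random metrics}
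\footnotetext{\emph{2020 Mathematics Subject Classification}: 31C12, 41A25, 35B60, 31C45, 35R60}}

\tableofcontents

\section{Introduction}

When a Laplace problem is solved by expansion in particular solutions, the accuracy is decided by a question of approximation theory. Let $X$ be a closed connected Riemannian manifold of dimension $d$, let $K\subset X$ be compact and let $\PP\subset X\setminus K$ be finite. We write $|x-y|$ for the distance, $\|\cdot\|_K$ for the supremum norm on $K$, and $\HH_n$ for the space of real harmonic functions on $X\setminus\PP$ that are $O(|x-w|^{-n})$ near each $w\in\PP$. Given $h:K\to\R$, at what exponential rate does
\[E_n(h)=\inf_{h_n\in\HH_n}\|h-h_n\|_K\]
tend to zero?

In dimension two the answer is known. For regular $K$, one has $\limsup E_n(h)^{1/n}\leq e^{-t}$ exactly when $h$ extends harmonically to the set where the Green function of $X\setminus K$ with poles at $\PP$ is less than $t$. In the plane this goes back to Walsh \cite{Wa}. It was extended to all compact surfaces by Nahon and Oudet \cite[Th.~3]{NO}, whose work is our starting point.

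Much less is known when $d\geq3$. For sufficiently regular compact subsets of $\R^d$, approximation by harmonic polynomials converges geometrically if and only if $h$ extends to \emph{some} neighbourhood of $K$; see Bagby and Levenberg \cite{BL}, Andrievskii \cite{An} and the survey \cite[\S6]{Le}. These results do not match the rate with the neighbourhood. Zahariuta \cite{Za} introduced substitutes for the Green function, defined by extremal problems over the harmonic functions themselves. The related estimates on propagation of smallness \cite{ARRV,LM} and on Runge approximation \cite{RS} involve H\"older exponents that are not identified.

The planar proofs rest on the subharmonicity of $\log|f|$ for holomorphic $f$. Its usual replacement in higher dimension is a Carleman estimate. To obtain matching direct and inverse theorems one would like such an estimate for a weight and for its opposite, that is, a \emph{limiting Carleman weight} \cite{KSU}. When $d\geq3$ these weights exist only for metrics that are locally conformal to a product with a line \cite{DKSU}, and a generic metric has none \cite{LS}.

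We show that an exact theory nevertheless exists for typical metrics. This paper has two aims:
\begin{itemize}
\item[1)] We prove the Bernstein--Walsh theorem in every dimension, for almost every smooth metric in a given conformal class. Although the problem is linear, the rate is governed by the nonlinear operator $\Delta_dU=\dv(|\nabla U|^{d-2}\nabla U)$.
\item[2)] We prove, for the same metrics, an optimal analogue of the two-constants theorem of Hadamard and Nevanlinna.
\end{itemize}

\subsection{Main result}

From now on $d\geq3$, and $g$ is an arbitrary smooth metric on $X$. Let $(e_j)_{j\geq1}$ be a real orthonormal basis of Laplace eigenfunctions, ordered by eigenvalue. Fix positive numbers $\alpha_j$ such that
\begin{equation}\label{eq_alpha}
\alpha_j=O(j^{-k})\ \text{ for every }k,\qquad \alpha_j^{-1}=O(\exp(j^\eps))\ \text{ for every }\eps>0.
\end{equation}
An example is $\alpha_j=\eta\, e^{-(\log j)^2}$, with $\eta>0$ as small as we wish. Let the $\om_j$ be independent and uniform in $[-1,1]$, and set
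\[\sigma_\om=\sum_{j}\alpha_j\om_je_j,\qquad g_\om=e^{4\sigma_\om/(d-2)}g.\]
Each $g_\om$ is a smooth metric. \emph{Harmonic} will mean harmonic for $g_\om$.

A function is \emph{$d$-harmonic} if it is a continuous weak solution of $\Delta_dU=0$. This notion is conformally invariant, so it does not depend on $\om$. We call $K\subsetneq X$ \emph{regular} if it is the closure of a nonempty open set with Lipschitz boundary. If $\PP$ meets every component of $X\setminus K$, there is a unique continuous function $\GG=\GG_{K,\PP}:X\to[0,+\infty]$ such that
\begin{equation}\label{eq_green}
\begin{gathered}
\Delta_d\GG=0\ \text{ in }X\setminus(K\cup\PP),\qquad \GG=0\ \text{ on }K,\\
\GG(x)=-\log|x-w|+O(1)\ \text{ near each }w\in\PP.
\end{gathered}
\end{equation}
For $d=2$ these conditions define the potential used in \cite{NO}.

\begin{theorem}\label{mr_BW}
For almost every $\om$ the following holds. Let $K$ be any regular compact set, let $\PP\subset X\setminus K$ be any finite set meeting every component of $X\setminus K$, and let $h:K\to\R$ and $t>0$.
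\begin{itemize}
\item[(a)] If $h$ extends harmonically to $\{\GG_{K,\PP}<t\}$, then $\limsup_{n\to\infty}E_n(h)^{1/n}\leq e^{-t}$.
\item[(b)] If $\limsup_{n\to\infty}E_n(h)^{1/n}\leq e^{-t}$, then $h$ extends harmonically to $\{\GG_{K,\PP}<t\}$.
\end{itemize}
\end{theorem}

Let $D\subsetneq X$ be an open set with Lipschitz boundary that contains $K$. The \emph{capacitary potential} $U_{K,D}$ is the continuous function equal to $0$ on $K$, equal to $1$ outside $D$, and $d$-harmonic in $D\setminus K$.

\begin{theorem}\label{mr_two}
For almost every $\om$ the following holds. For all $K\subset D$ as above and all $0<s<s'<1$, there is a constant $C$ such that every bounded harmonic function $u$ in $D$ satisfies
\begin{equation}\label{eq_two}
\|u\|_{\{U_{K,D}\leq s\}}\leq C\,\|u\|_K^{1-s'}\,\|u\|_D^{s'}.
\end{equation}
No such inequality holds with $0<s'<s$.
\end{theorem}

\begin{remark}
The theorems hold for a $C^\infty$-dense set of metrics in every conformal class, but not for all metrics. In $\R^d$, let $K$ be the closed $\eta$-neighbourhood of a fixed segment of the $x_d$-axis centred at $0$. The function $\operatorname{Re}\,(1-x_1-ix_2)^{-1}$ is approximated on $K$ by its Taylor polynomials with error $O(\eta^n)$, and it is singular at distance $1$ from the origin. A segment has positive $d$-capacity, so the $d$-harmonic Green function of $K$ with pole at infinity is bounded on $\{|x|\leq2\}$ independently of $\eta$. Hence the analogue of (b) for harmonic polynomials fails for small $\eta$. In the same way, the functions $\operatorname{Re}\,(x_1+ix_2)^n$ violate \eqref{eq_two} for any metric that is flat on an open set. We make no claim about the rate for a given real-analytic metric, and our constants are not explicit.
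\end{remark}

The operator $\Delta_d$ appears for the following reason. H\"ormander's condition for a Carleman weight is a sign condition on a Poisson bracket, at each point of a sphere of codirections. The \emph{average} of the bracket over this sphere is a multiple of $\Delta_d$ applied to the weight. We show that, for almost every metric and up to a subexponential loss, only the average matters.

Several ideas come from elsewhere. That small random perturbations restore phase-space volume asymptotics for non-selfadjoint operators is due to Hager and Sj\"ostrand \cite{HS,Sj}, and the last section adapts their determinant calculus. Here we need a bound on the \emph{smallest} singular value, which a determinant alone does not give. We obtain it from a continuous version of a principle of robust control: a matrix that stays invertible under small diagonal perturbations has an inverse of moderate norm after a diagonal conjugation; see Doyle \cite{Do} and, for the role of cycles, Rump \cite{Ru}. The twisted operator that we use is of the type introduced by Hatano and Nelson \cite{HN}.

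\subsection{Organisation of the paper}

Section \ref{sec_facts} collects facts on $d$-harmonic functions and local estimates for elliptic equations. In Section \ref{sec_weight} we construct a weight adapted to a twisted random Schr\"odinger operator on a closed manifold. Section \ref{sec_main} deduces the Carleman estimate and the two main theorems. The proof that the weight is $d$-harmonic is deterministic, and is given in Section \ref{sec_ident}.

\section{Some facts and notations on potentials and elliptic equations}\label{sec_facts}

\subsection{Conformal potentials}

We use the following facts from \cite{HKM}. The Dirichlet problem for $\Delta_d$ in a Lipschitz open set has a unique solution, which is continuous up to the boundary for continuous data. The comparison principle and the strong maximum principle hold. Bounded families of $d$-harmonic functions are locally equicontinuous.

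Let $K'$ increase to the interior of a regular set $K$ and $D'$ increase to $D$, through smooth sets. Then
\begin{equation}\label{eq_inner}
U_{K',D'}\longrightarrow U_{K,D}\quad\text{locally uniformly in }D\setminus K.
\end{equation}
Indeed these potentials are bounded in $W^{1,d}$, and any weak limit is $d$-harmonic in $D\setminus K$ with the same traces as $U_{K,D}$.

To construct $\GG$, put $r=|x-w|$ near each pole. For $r\leq2r_0$ with $r_0$ small, $\phi_+=-\log r-r$ is a supersolution and $\phi_-=-\log r+r$ is a subsolution. Let $\GG_\eps$ solve the Dirichlet problem with values $0$ on $K$ and $\log(1/\eps)$ on the spheres $r=\eps$, and let $m$ be its maximum on the spheres $r=r_0$. Comparison with a capacitary potential gives $\GG_\eps\leq\lambda m$ on $r=2r_0$, where $\lambda<1$ does not depend on $\eps$. Hence $\phi_--C\leq\GG_\eps\leq\phi_++C+\lambda m$ for $\eps\leq r\leq2r_0$. Thus $m$ is bounded, and a subsequence converges to a solution of \eqref{eq_green}. Uniqueness follows by comparison with $(1+\eps)\GG$.

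\subsection{Twisted operators and propagation of smallness}\label{subsec_twist}

Let $Y$ be a closed connected Riemannian manifold of dimension $d$, let $\theta$ be a smooth real closed $1$-form, and let $q$ be a smooth function. Writing locally $\theta=\dd\vartheta$, we define a global operator on $Y$ by
\[P_t=P_t(q)=e^{-t\vartheta}(-\Delta+q)e^{t\vartheta}.\]
Its transpose is $P_{-t}$.

We use the theorem of Logunov and Malinnikova \cite{LM}. Suppose that $\dv(A\nabla u)=0$ in the ball $B_2\subset\R^d$, with $A$ symmetric, uniformly elliptic and Lipschitz. If $|u|\leq1$ in $B_2$, and $|u|\leq\eps$ on a subset of $B_1$ of measure at least $c_0$, then $|u|\leq C\eps^\beta$ in $B_{3/2}$. Here $C$ and $\beta\in(0,1)$ depend only on $c_0$ and on the bounds for $A$. For real $q$ this applies to $-\Delta+q$ on small balls, after division by a positive solution.

\begin{lemma}\label{lem_pole}
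Let $q$ be real and $c_0>0$. There are $r_0,\beta\in(0,1)$ and $C$, uniform for $q$ bounded in $C^1$, with the following properties. Let $t\geq1$, $0<\rho\leq r_0$, and let $u$ be a real solution of $P_{\pm t}u=\lambda\delta_y$ on $Y$.
\begin{itemize}
\item[(i)] If $s\leq2r_0$ and $S=\sup_{s\leq|x-y|\leq2s}|u|$, then $|\lambda|\leq Ce^{Cts}s^{d-2}S$, and on $B(y,s)$ we have $|u(x)|\leq Ce^{Cts}(S+|\lambda||x-y|^{2-d})$.
\item[(ii)] Let $\rho\leq r\leq r_0$. Suppose that $|u|\leq1$ on $B(x_0,8r)\setminus B(y,\rho)$, and that $|u|\leq\eps$ on a subset of $B(x_0,4r)$ of measure at least $c_0r^d$. Then $|u|\leq Ce^{Ctr}(r/\rho)^d\eps^\beta$ on $B(x_0,r)\setminus B(y,\rho)$.
\item[(iii)] If $\lambda=1$ and $|u|\leq\Lambda$ outside $B(y,\rho)$, with $\Lambda\geq1$, then $|u|\geq(e^t\Lambda)^{-C}$ on a set of measure at least $\frac23\vol(Y)$.
\end{itemize}
\end{lemma}

\begin{proof}
On a ball of radius $s$, multiplication by $e^{\pm t\vartheta}$ reduces the equation to $t=0$ at the cost of a factor $e^{Cts}$.

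(i) Testing the equation against a cut-off times a positive solution bounds $\lambda$. For the second estimate, subtract $\lambda$ times the Dirichlet Green function of $B(y,s)$ and use the maximum principle.

(ii) If $y\notin B(x_0,6r)$, then $u$ is a solution bounded by $1$ in $B(x_0,5r)$, and the quoted theorem applies along chains of balls. Otherwise choose $c_1<1/4$ such that $B(y,c_1r)$ has measure at most $c_0r^d/2$. By (i) with $s=\rho$, we have $|u|\leq Ce^{Ctr}$ on $B(x_0,8r)\setminus B(y,c_1r/2)$. Chains of boundedly many balls give $|u|\leq Ce^{Ctr}\eps^\beta$ on $B(x_0,7r)\setminus B(y,c_1r)$. We conclude by (i) with $s=c_1r$.

(iii) We may assume that $B(y,2r_0)$ has measure less than $\vol(Y)/6$. If $|u|\leq\eps$ on a set of measure $\vol(Y)/3$, chains of balls give $|u|\leq Ce^{Ct}\Lambda\eps^\beta$ outside $B(y,2r_0)$. By (i), $1\leq Ce^{Ct}\Lambda\eps^\beta$.
\end{proof}

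\subsection{Growth near a pole}

The next lemma holds for every smooth metric. For $k>0$ it is the classical estimate behind strong unique continuation \cite[\S17.2]{Ho}. We recall the proof because we also need $k<0$.

\begin{lemma}\label{lem_growth}
Let $w\in X$ and $r=|x-w|$. For every sufficiently small $r_1>0$ there is $C$ with the following property. If $u$ is harmonic for $0<r<2r_1$ and $u=O(r^k)$ as $r\to0$, where $|k|\geq2$, then
\[|u(x)|\leq C^{|k|}\,r^{k-d}\sup_{r_1/4\leq r\leq r_1}|u|\qquad(0<r\leq r_1/4).\]
\end{lemma}

\begin{proof}
Write the metric as $\dd r^2+r^2g_r$, and let $J$ be the density of the volume of $g_r$ with respect to that of the round metric $g_0$. Put $s=-\log r$ and $v=r^{(d-2)/2}J^{1/2}u$. The equation becomes $v''=A(s)v$, where $A(s)$ is self-adjoint on $L^2(S^{d-1})$. For large $s$ we have $\langle Af,f\rangle\simeq\|f\|_{H^1}^2$ and $|\langle A'f,f\rangle|\leq Ce^{-s}\langle Af,f\rangle$.

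Let $\varphi=ks+B|k|e^{-s}$, and take $s$ so large that $|k|/2\leq|\varphi'|\leq2|k|$. Then $e^\varphi(\partial_s^2-A)e^{-\varphi}=S+T$, with $S=\partial_s^2+\varphi'^2-A$ and $T=-2\varphi'\partial_s-\varphi''$. For compactly supported $f$, with $I=\int e^{-s}|f|^2$,
\begin{gather*}
\langle[S,T]f,f\rangle=\int4\varphi''|f'|^2+(4\varphi'^2\varphi''-\varphi'''')|f|^2-2\varphi'\langle A'f,f\rangle,\\
\int e^{-s}\langle Af,f\rangle\leq(4k^2+1)I+\|Sf\|\,I^{1/2}.
\end{gather*}
The second line comes from pairing $Sf$ with $e^{-s}f$. Since $\|(S+T)f\|^2\geq\|Sf\|^2+\langle[S,T]f,f\rangle$, we get $\|(S+T)f\|^2\geq I$ if $B$ is a large constant.

The function $e^\varphi v$ and its derivatives decay exponentially as $s\to\infty$. We may therefore take $f=\chi e^\varphi v$, with $\chi=1$ for $r\leq r_1/3$ and $\chi=0$ for $r\geq r_1/2$. Interior estimates give the pointwise bound.
\end{proof}

\section{Construction of a weight}\label{sec_weight}

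We keep the notation of Section \ref{subsec_twist} and let the potential be random.

\begin{definition}\label{def_adm}
A family of smooth real functions $q(\om)$ on $Y$, indexed by $\om\in[-1,1]^\N$, is \emph{admissible} if:
\begin{itemize}
\item[(Q1)] $q(\om)=q^0+\sum\om_jq^1_j+\sum\om_j\om_kq^2_{jk}$, with absolute convergence in every $C^m$.
\item[(Q2)] $-\Delta+q(\om)$ is invertible for every $\om$.
\item[(Q3)] There are $m_0$, $C$ and numbers $\Xi_J\geq1$, with $\log\Xi_J=O(J^\eps)$ for every $\eps>0$, such that for all $\om$, all $J$ and all smooth real $b$, some $z\in\R^J$ satisfies
\[|z|_\infty\leq\Xi_J\|b\|_\infty,\qquad\|Dq(\om)z-b\|_\infty\leq C\|b\|_{C^{m_0}}/J.\]
\end{itemize}
\end{definition}

Here $Dq$ is the differential in $\om$, and $\R^J$ stands for the first $J$ coordinates. Define
\[\EE(\chi)=\int_Y|\theta+\dd\chi|^d,\qquad\chi\in W^{1,d}(Y).\]
By strict convexity, $\EE$ has a minimizer $V_0$, unique up to a constant.

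\begin{theorem}\label{th_core}
Let $q$ be admissible. Almost surely there are $t_n\in[n,n+1]$, for all large $n$, such that $P_{t_n}(q(\om))$ is invertible and
\[\big\|e^{-t_nV_0}P_{t_n}^{-1}e^{t_nV_0}\big\|_{L^2\to L^2}\leq e^{o(n)}.\]
\end{theorem}

We first show that $P_t$ stays invertible under small complex changes of $\om$. We then construct a weight from the kernel of $P_t^{-1}$, and show that a large loss for this weight would contradict the first step. The weight is identified by the next proposition, whose proof we postpone to Section \ref{sec_ident}.

\begin{proposition}\label{prop_ident}
Let $q$ be a fixed smooth real function and let $V$ be H\"older continuous. Suppose that, along a sequence $t\to+\infty$, the operator $P_t$ is invertible and $\|e^{-tV}P_t^{-1}e^{tV}\|_{L^2\to L^2}\leq e^{o(t)}$. Then $V-V_0$ is constant.
\end{proposition}

\subsection{Invertibility under perturbation}

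\begin{lemma}\label{lem_zero}
Let $f$ be holomorphic on $\{z\in\C^J:|z|_\infty<3\}$, with $|f|\leq e^N$ and $N\geq1$. Let $E$ be the set of $x\in Q=[-1,1]^J$ such that $|f(x)|\geq e^{-N}$ and $f(x+z_0)=0$ for some $|z_0|_\infty\leq\eta$. Then $|E|\leq CN^2J^2\eta\,|Q|$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
We may assume that $NJ\eta$ is small. Let $x\in E$ and expand $f(x+z)=\sum f_k(z)$ in homogeneous polynomials. For some $k\geq1$ we have $|f_k(z_0)|\geq2^{-k}|f(x)|$. Write $z_0=\eta(v+iv')$ with $v,v'\in Q$. The polynomial $\lambda\mapsto f_k((v+\lambda v')/2)$ is bounded by $\|f_k\|_Q$ on $[-1,1]$, hence by $(1+\sqrt2)^k\|f_k\|_Q$ at $\lambda=i$. So $\|f_k\|_Q\geq(10\eta)^{-k}|f(x)|$.

The Brudnyi--Ganzburg inequality \cite{BG} states that $\|f_k\|_Q\leq(4J|Q|/|F|)^k\|f_k\|_F$ for measurable $F\subset Q$. Thus, for at least half of the $v\in Q$, the $k$-th Taylor coefficient of $f_v(\zeta)=f(x+\zeta v)$ has modulus at least $(80J\eta)^{-k}|f(x)|$.

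If $f_v$ has no zero in $|\zeta|<\rho\leq1$, Harnack's inequality for $2N-\log|f_v/f(x)|$ gives $|f_v|\leq e|f(x)|$ on $|\zeta|\leq\rho/4N$. That coefficient is then at most $e(4N/\rho)^k|f(x)|$. Consequently, for half of the $v$, the function $f_v$ has a zero of modulus at most $\rho=CNJ\eta$.

Fix $v$, and let $E_v$ be the set of $x\in Q$ with $|f(x)|\geq e^{-N}$ for which such a zero exists. By Jensen's formula, for any $x_0$ the set $\{\tau\in[0,1/J]:x_0+\tau v\in E_v\}$ has measure at most $CN\rho$. Integration over $x_0\in(1+1/J)Q$ gives $|E_v|\leq CNJ\rho|Q|$. Averaging over $v$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop_robust}
There is $A\geq1$ such that, for every $B\geq1$, there is $A'$ with the following property. Almost surely, for all large $n$, some $t\in[n,n+1]$ satisfies:
\begin{itemize}
\item[1)] $P_t(q(\om+z))$ is invertible for all $z\in\C^J$ with $|z|_\infty\leq n^{-A'}$, where $J=\lceil n^B\rceil$;
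\item[2)] $\|P_t(q(\om))^{-1}\|_{L^2\to L^2}\leq\exp(n^A)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $P_t(q(\om))=(1+T)(1-\Delta)$. The operator $T$ has order $-1$. Its Schatten norm of exponent $p=d+1$ is at most $C(1+|t|)^2$, for complex $t$ and complex $|\om_j|\leq3$. The regularized determinant $f(t,\om)=\det_p(1+T)$ is holomorphic in $t$ and in any finite set of coordinates, and it vanishes exactly when $P_t$ is not invertible. By Carleman's inequalities \cite[XI.9]{DS}, both $|f|$ and $|f|\,\|(1+T)^{-1}\|$ are at most $\exp(C(1+|t|)^{2p})$.

By (Q2) and compactness, $|f(0,\om)|\geq c>0$ on $[-1,1]^\N$. Put $N=n^{2p+1}$. Cartan's minimum modulus theorem \cite[Ch.~I, Th.~11]{Lv} shows that, for large $n$ and every real $\om$, we have $|f(t,\om)|\geq e^{-N}$ on at least half of $[n,n+1]$. These values of $t$ satisfy 2) with $A=2p+2$.

For fixed $t$, apply Lemma \ref{lem_zero} to the first $J$ coordinates. If $A'$ is large, the probability that $|f(t,\om)|\geq e^{-N}$ and 1) fails is at most $n^{-2}$. By Fubini's theorem, the probability that no $t$ works is at most $2n^{-2}$. The Borel--Cantelli lemma concludes the proof.
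\end{proof}

\subsection{The weight associated to the Green kernel}\label{subsec_weight}

Fix a large $n$ and a value of $t$ given by Proposition \ref{prop_robust}. The exponent $B$ will be chosen in Section \ref{subsec_cycle}. Let $G(x,y)$ be the kernel of $P_t^{-1}$. Let $\beta$ be the exponent of Lemma \ref{lem_pole}, for a constant $c_0$ such that $|B(x,4r)|-|B(y,r)|-|B(y',r)|\geq2c_0r^d$ for all small balls. Choose $\gamma\in(0,1)$ with $8^\gamma(1-\beta/2)<1$, and put
\[\rho=n^{-(A+1)/\gamma}.\]
Let $\kappa\in(0,1/4)$ be a small constant, to be fixed later. The constants in this subsection do not depend on it. Partition $Y$ into the Voronoi cells $Y_1,\dots,Y_M$ of a maximal $\kappa\rho/2$-separated set $\{c_i\}$. Each $Y_i$ has diameter at most $\kappa\rho$ and contains $B(c_i,\kappa\rho/4)$, and $M\simeq(\kappa\rho)^{-d}$. Set
\[k(x,y)=|G(x,y)|\,\mathbf 1_{|x-y|\geq\rho},\qquad k_{ij}=\sup_{Y_i\times Y_j}k.\]
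A \emph{cycle} is a cyclically ordered list of distinct cells $Y_{i_1},\dots,Y_{i_\ell}$. Its \emph{mean} is $(k_{i_1i_2}\cdots k_{i_\ell i_1})^{1/\ell}$. Let $\Lambda$ be the maximum of $1$ and of all these means, and put $N=t+\log\Lambda$. Interior estimates give $k\leq C\rho^{-d}\exp(n^A)$. Hence $N\leq n^{A+1}$, so that $N\rho^\gamma\leq1$ and $t\rho\leq1$.

\begin{proposition}\label{prop_weight}
There is a function $\psi:Y\to\R$ such that
\begin{equation}\label{eq_modulus}
|\psi(x)-\psi(y)|\leq m(|x-y|),\qquad m(s)=C\big(Ns^\gamma+\log(1+s/\rho)\big),
\end{equation}
and such that $\tilde G(x,y)=e^{-\psi(x)}G(x,y)e^{\psi(y)}$ satisfies
\begin{equation}\label{eq_kernel}
|\tilde G(x,y)|\leq C\big(\Lambda+|x-y|^{2-d}\big).
\end{equation}
If $\Lambda>1$, then after relabelling there are a cycle $Y_1,\dots,Y_\ell$ and points $x_i,y_i\in Y_i$, with indices modulo $\ell$, such that $|x_i-y_{i+1}|\geq\rho$ and $|\tilde G(x_i,y_{i+1})|\geq c\Lambda$.
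\end{proposition}

\begin{proof}
Let $W_i$ be the maximum of $\prod(k_{i_\nu i_{\nu+1}}/\Lambda)$ over all paths starting at $i$, including the empty path. It is finite and positive, and $k_{ij}\leq\Lambda W_i/W_j$. Equality holds along any cycle of mean $\Lambda$. We regard $W$ as a function on $Y$, constant on each cell.

\emph{Step 1: $\log(\max W/\min W)\leq CN$.} If $W(y)=\max W$, then $|G(\cdot,y)|\leq\Lambda$ outside $B(y,\rho)$. Lemma \ref{lem_pole}(iii) gives $W\geq e^{-CN}\max W$ on more than half of $Y$. The same argument for $G(x,\cdot)$, with $W(x)=\min W$, gives $W\leq e^{CN}\min W$ on more than half of $Y$. These two sets meet.

\emph{Step 2: two envelopes.} Define the positive functions
\[a(x)=\sup_y\frac{k(x,y)W(y)}{\Lambda},\qquad b(y)=\sup_x\frac{k(x,y)}{\Lambda\,a(x)}.\]
Then
\begin{equation}\label{eq_ab}
a\leq W\leq1/b,\qquad k(x,y)\leq\Lambda\,a(x)b(y).
\end{equation}
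Moreover $a$ is the supremum of the moduli of the functions $u_y=G(\cdot,y)W(y)/\Lambda$, each taken outside the $\rho$-ball around its pole. Likewise $b$ is the supremum for the functions $v_x=G(x,\cdot)/(\Lambda a(x))$.

Fix $x_0$. Let $a_r$ and $b_r$ be the suprema of $a$ and $b$ on $B(x_0,r)$, and put $\Phi(r)=\log^+(a_rb_r)$. Let $\rho\leq r\leq r_0$. For any $x,y$, the product of $u_y/a_{8r}$ and $v_x/b_{8r}$ has modulus at most $1/(a_{8r}b_{8r})$ outside the two $\rho$-balls, because $ab\leq1$. So one of the two factors has modulus at most $e^{-\Phi(8r)/2}$ on a subset of $B(x_0,4r)$ of measure $c_0r^d$. We apply Lemma \ref{lem_pole}(ii) to that factor and bound the other by $1$. Taking suprema, we find
\[\Phi(r)\leq(1-\beta/2)\,\Phi(8r)+C\big(1+Nr+\log(r/\rho)\big).\]
Step 1 gives $\Phi\leq CN$ at every scale. By iteration and the choice of $\gamma$, we obtain $\Phi(r)\leq CNr^\gamma+C\log(2r/\rho)$ for all $r\geq\rho$. Thus
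\[\log a(x)+\log b(y)\leq C+m(|x-y|)\qquad(x,y\in Y),\]
if the constant in $m$ is large enough.

\emph{Step 3: the weight.} Put $\psi(x)=\sup_{x'}\big(\log a(x')-m(|x-x'|)\big)$. Since $m$ is increasing and subadditive, \eqref{eq_modulus} holds. Also
\begin{equation}\label{eq_sandwich}
a\leq e^\psi\leq C/b.
\end{equation}
With \eqref{eq_ab}, this proves \eqref{eq_kernel} for $|x-y|\geq\rho$. Since $m(2\rho)\leq C$, Lemma \ref{lem_pole}(i) with $s=\rho$ proves it for $|x-y|<\rho$.

Finally, if $\Lambda>1$, take a cycle of mean $\Lambda$ and points with $k(x_i,y_{i+1})\geq\Lambda W_i/(2W_{i+1})$. Then $a(x_i)\geq W_i/2$ and $b(y_i)\geq1/(2W_i)$. By \eqref{eq_sandwich} and $m(\rho)\leq C$, the function $e^\psi$ is comparable to $W_i$ on $Y_i$. The last assertion follows.
\end{proof}

\subsection{The loss is subexponential}\label{subsec_cycle}

\begin{proposition}\label{prop_loss}
For suitable constants $\kappa$ and $B$, we have $\log\Lambda=o(n)$.
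\end{proposition}

\begin{proof}
We shall find $C_1$ such that $\Lambda\leq n^{C_1}\Xi_J^2$ for large $n$. This suffices, by (Q3). Suppose the contrary, with $C_1$ large and chosen last. We will construct a perturbation that contradicts Proposition \ref{prop_robust}.

Near $(x_i,y_{i+1})$ the kernel $G$ solves the homogeneous equation in each variable. Gradient estimates on balls of radius $\rho/4$ and \eqref{eq_kernel} show that $G$ varies on $Y_i\times Y_{i+1}$ by at most $C\kappa\Lambda e^{\psi(x_i)-\psi(y_{i+1})}$. We fix $\kappa$ so small that
\begin{equation}\label{eq_edge}
\tilde G\text{ has constant sign and }|\tilde G|\geq c\Lambda\text{ on }Y_i\times Y_{i+1}.
\end{equation}

Let $\rho'=n^{-C_2}<\kappa\rho/4$, with $C_2$ so large that $m(2\rho')+\rho'/\rho\leq M^{-5}$. Put $B_i=B(c_i,\rho')$ for $1\leq i\leq\ell$. Choose $\phi_i\geq0$ supported in $B_i$, with $\int\phi_i=1$ and $\|\phi_i\|_{C^j}\leq C_j\rho'^{-d-j}$. Equip the continuous complex functions on $Y$ with the norm
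\[\|u\|_*=\|u\|_\infty+M^5\max_i\osc_{B_i}u.\]
We also write $\tilde G$ for the operator with kernel $\tilde G$. By \eqref{eq_kernel}, \eqref{eq_modulus} and the gradient estimate for the inhomogeneous equation on $B(c_i,\rho)$,
\begin{equation}\label{eq_star}
\|\tilde Gh\|_*\leq C\big(\Lambda\|h\|_{L^1}+\|h\|_\infty\big).
\end{equation}

Let $f=\sum\zeta_i\phi_i$, with independent uniform phases $\zeta_i$. By \eqref{eq_edge}, the coefficient of $\zeta_{i+1}$ in $\tilde Gf(c_i)$ has modulus at least $c\Lambda$. So $|\tilde Gf(c_i)|\leq\eps\Lambda$ has probability at most $C\eps$. We may therefore fix the phases so that
\begin{equation}\label{eq_phase}
|\tilde Gf(c_i)|\geq c_1\Lambda/\ell\quad\text{for every }i.
\end{equation}
Since $\Lambda\geq\rho'^{-d}$, we also have $\|\tilde Gf\|_*\leq C\ell\Lambda$.

Let $Z_i\in\R^J$ be given by (Q3) for $b=\phi_i$. For $z\in\C^\ell$ with $|z|_\infty\leq R:=2\ell/(c_1\Lambda)$, write
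\[b_z=q\Big(\om+\sum z_iZ_i\Big)-q(\om)=\sum z_i\phi_i+r_z.\]
By (Q1) and (Q3),
\[\|r_z\|_\infty\leq CR\big(M\rho'^{-d-m_0}/J+M^2R\,\Xi_J^2\rho'^{-2d}\big).\]
Choosing first $B$ and then $C_1$ large, we obtain $\|r_z\|_\infty\leq RM^{-4}$ and $|\sum z_iZ_i|_\infty\leq n^{-A'}$. Define
\[T_zu=\tilde G\Big(\sum z_i\big(u-u(c_i)\big)\phi_i+r_zu\Big).\]
By \eqref{eq_star}, the norm of $T_z$ for $\|\cdot\|_*$ is at most $CR\Lambda(\ell M^{-5}+M^{-4})\leq CM^{-3}$. Hence $u_z=(1+T_z)^{-1}\tilde Gf$ is well defined and continuous in $z$, and
\[\|u_z-\tilde Gf\|_\infty\leq CM^{-3}\ell\Lambda\leq c_1\Lambda/(2\ell)\]
for large $n$. By \eqref{eq_phase}, the map $z\mapsto(-\zeta_i/u_z(c_i))_i$ sends the polydisc $|z|_\infty\leq R$ into itself. Brouwer's theorem provides a fixed point. At this point $\sum z_iu_z(c_i)\phi_i=-f$, so
\[\tilde G(b_zu_z)=-\tilde Gf+T_zu_z=-u_z.\]
Thus $e^\psi u_z$ is a nonzero element of the kernel of $P_t+b_z$. This contradicts Proposition \ref{prop_robust}.
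\end{proof}

\begin{proof}[Proof of Theorem \ref{th_core}]
Normalize $\psi=\psi_n$ and $V_0$ to vanish at a fixed point. By \eqref{eq_kernel}, Schur's test and Proposition \ref{prop_loss}, we have $\|e^{-\psi_n}P_{t_n}^{-1}e^{\psi_n}\|\leq e^{o(n)}$. Now $N\leq2n$, so \eqref{eq_modulus} gives
\[|\psi_n(x)-\psi_n(y)|/t_n\leq C|x-y|^\gamma+o(1).\]
Every subsequence of $\psi_n/t_n$ thus has a further subsequence that converges uniformly to a H\"older function $V$. This limit satisfies the hypothesis of Proposition \ref{prop_ident}, so $V=V_0$. Hence $\psi_n/t_n\to V_0$ uniformly, which proves the theorem.
\end{proof}

\section{Proof of the main approximation results}\label{sec_main}

\subsection{A Carleman estimate for $d$-harmonic weights}

A function $u$ is harmonic for $g_\om$ if and only if $v=e^{\sigma_\om}u$ solves $L_\om v=0$, where, with all operators taken in the metric $g$,
\[L_\om=-\Delta+q_X(\om),\qquad q_X(\om)=\Delta\sigma_\om+|\nabla\sigma_\om|^2.\]

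\begin{proposition}\label{prop_carleman}
Let $\Om\subsetneq X$ be a connected smooth open set whose boundary is split into two nonempty unions of components $\Gamma_0,\Gamma_1$. Let $U$ be $d$-harmonic in $\Om$, with $U=i$ on $\Gamma_i$. Almost surely, for every compact $E\subset\Om$, every $\eps>0$ and all large $t$,
\[\|e^{-tU}v\|_{L^2}\leq e^{\eps t}\,\|e^{-tU}L_\om v\|_{L^2}\qquad\text{for all smooth }v\text{ supported in }E.\]
\end{proposition}

\begin{proof}
By countability we may fix $E$ and $\eps$. Choose $\chi\in C_c^\infty(\Om)$, with $0\leq\chi\leq1$ and $\chi=1$ near $E$. Modify $g$ in a thin collar of $\partial\Om$, away from $\supp\chi$, to obtain a metric $g'$ that is a product near $\partial\Om$. As the collar shrinks we can arrange that $g'\to g$ uniformly. The corresponding potentials $U'$ then converge to $U$ weakly in $W^{1,d}$, by uniqueness of the minimizer, and hence locally uniformly. Fix $g'$ with $|U'-U|\leq\eps/4$ on $E$.

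Let $Y$ be the double of $(\overline\Om,g')$, with reflection $\iota$. Take a smooth function $\vartheta$ on $\overline\Om$, equal to $i$ near $\Gamma_i$. Extend $\dd\vartheta$ to a closed form $\theta$ on $Y$ with $\iota^*\theta=-\theta$. By uniqueness we can normalize the minimizer so that $V_0\circ\iota=-V_0$. Then $V_0$ vanishes on $\partial\Om$, and so $\vartheta+V_0=U'$ in $\Om$.

Let $(e'_j)$ be an eigenbasis of $Y$, let $\om'$ be an independent copy of $\om$, and put
\[q(\om,\om')=\chi\,q_X(\om)+(1-\chi)\Big(\mu+\sum\alpha_j\om'_je'_j\Big),\]
where $\mu$ is a large constant. We check that this family is admissible, once the two sequences of coordinates are interlaced. Property (Q1) follows from \eqref{eq_alpha}.

For (Q2), we show that $-\Delta+q$ is positive definite for large $\mu$. Otherwise, letting $\mu\to\infty$ and using compactness, we find $\om$ and a nonzero $v\in H^1$, vanishing outside $\{\chi=1\}$, such that
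\[0\geq\int_X|\nabla v|^2+q_X(\om)v^2=\int_Xe^{2\sigma_\om}|\nabla(e^{-\sigma_\om}v)|^2.\]
This is impossible.

For (Q3), note that $Dq_X(\om)z=e^{-2\sigma_\om}\dv(e^{2\sigma_\om}\nabla s)$, where $s=\sum\alpha_jz_je_j$. Given $b$ on $Y$, use a fixed cut-off and a fixed bump function outside $\supp\chi$ to construct $\tilde b$ on $X$ with $\tilde b=b$ on $\supp\chi$ and $\int e^{2\sigma_\om}\tilde b=0$. Solve $\dv(e^{2\sigma_\om}\nabla s)=e^{2\sigma_\om}\tilde b$, and keep the first $J$ terms in the eigenfunction expansion of $s$. Truncate in the same way the expansion of $b$ in the basis $(e'_j)$. By elliptic regularity and Weyl's law, the resulting error is at most $C\|b\|_{C^{m_0}}/J$ for some $m_0=m_0(d)$. The coordinates are at most $C\|b\|_\infty\max_{j\leq J}\alpha_j^{-1}$. By \eqref{eq_alpha}, this is (Q3).

We apply Theorem \ref{th_core} to $e^{-t\vartheta}v$. For almost every $(\om,\om')$,
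\[\|e^{-tU'}v\|_{L^2}\leq e^{o(t)}\|e^{-tU'}L_\om v\|_{L^2}\]
for $t=t_n$. Changing $t$ by at most $2$ only changes the constant, so this holds for all large $t$. The inequality does not involve $\om'$. By Fubini's theorem it holds for almost every $\om$, and we may replace $U'$ by $U$.
\end{proof}

\subsection{The two-constants theorem}

\begin{proof}[Proof of Theorem \ref{mr_two}]
Choose a countable family of smooth open sets such that any compact set and any neighbourhood of it are separated by the boundary of a member of the family. Fix $\om$ such that Proposition \ref{prop_carleman} holds for all the sets $\Om$ and splittings obtained from two nested members. The rest of the argument is deterministic.

Write $U=U_{K,D}$. By the maximum principle it suffices to estimate $u$ on $\{U=s\}$. Let $\eps>0$ be small. By \eqref{eq_inner}, the family provides a smooth compact set $K'$ in the interior of $K$, and a smooth open set $D'\Subset D$, such that $U'=U_{K',D'}$ is within $\eps$ of $s$ on $\{U=s\}$. Let $\Om$ be a component of $D'\setminus K'$ that meets $\{U=s\}$. Its boundary meets both $\partial K'$ and $\partial D'$.

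Normalize $\|u\|_D=1$ and let $\|u\|_K\leq e^{-t}$; we may assume that $t$ is large. Choose $\chi\in C_c^\infty(\Om)$ with $\chi=1$ near $\Om\cap\{U=s\}$, such that $\supp\nabla\chi$ lies in the union of the interior of $K$ and of $\{U'>1-\eps\}$. With $v=e^{\sigma_\om}u$, interior estimates give
\[\|e^{-tU'}L_\om(\chi v)\|_{L^2}\leq Ce^{-t}+Ce^{-t(1-\eps)}.\]
Proposition \ref{prop_carleman} and interior estimates now yield $|u|\leq Ce^{-t(1-s-4\eps)}$ on $\Om\cap\{U=s\}$. This proves \eqref{eq_two}.

We turn to optimality. Suppose that \eqref{eq_two} holds with some $s'<s$, and let $0<\eps<s-s'$. Let $G_X$ be the Green function of the closed manifold $(X,g_\om)$. Fix $x$ with $U(x)=s$ and $y\notin\overline D$, and put $h=G_X(\cdot,x)-G_X(\cdot,y)$.

Let $\mu$ be a signed measure on $K$ of total mass zero. Let $\|\mu\|_D^*$ be the supremum of $\int u\,\dd\mu$ over harmonic $u$ with $\|u\|_D\leq1$. The potential $G_X\mu-G_X\mu(y)$ is harmonic outside $K$. It is $O(\|\mu\|)$ on compact subsets of $X\setminus K$, and $O(\|\mu\|^*_D)$ on compact subsets of $X\setminus\overline D$. The pair $(X\setminus D,X\setminus K)$ has potential $1-U$. Applying \eqref{eq_two} to inner approximations of this pair, we get for every $n$
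\[\Big|\int h\,\dd\mu\Big|\leq C\|\mu\|^{1-s+\eps}(\|\mu\|_D^*)^{s-\eps}\leq Ce^{-n(s-\eps)}\|\mu\|+Ce^{n(1-s+\eps)}\|\mu\|_D^*.\]
By the Hahn--Banach theorem there are harmonic functions $u_n$ in $D$ with $\|h-u_n\|_K\leq Ce^{-n(s-\eps)}$ and $\|u_n\|_D\leq Ce^{n(1-s+\eps)}$. Our assumption gives
\[\|u_{n+1}-u_n\|_{\{U\leq s\}}\leq Ce^{-n(s-s'-\eps)},\]
so $u_n$ converges uniformly on $\{U\leq s\}$. Every component of $\{U<s\}$ meets the interior of $K$, so the limit equals $h$ on $\{U<s\}$, by unique continuation. But $x$ lies in the closure of this set by the strong maximum principle, and $h$ tends to infinity at $x$. This is a contradiction.
\end{proof}

\subsection{From two constants to prescribed poles}

\begin{proof}[Proof of Theorem \ref{mr_BW}]
Fix $\om$ as in Theorem \ref{mr_two}. Let $0<\eta<s<S$, put $\lambda=(s-\eta)/(S-\eta)$, and let $\eps>0$ be small. For functions $u$ harmonic on the largest set involved, we have
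\begin{align}
\|u\|_{\{\GG\leq s\}}&\leq C\,\|u\|_K^{1-s/S-\eps}\,\|u\|_{\{\GG<S\}}^{s/S+\eps},\label{eq_in}\\
\|u\|_{\{\GG\geq s\}}&\leq C\,\|u\|_{\{\GG>S\}}^{\lambda-\eps}\,\|u\|_{\{\GG>\eta\}}^{1-\lambda+\eps}.\label{eq_out}
\end{align}
For \eqref{eq_in}, take a smooth $D$ with $\{\GG\leq S-\delta\}\subset D\subset\{\GG<S\}$. The comparison principle gives $U_{K,D}\leq\GG/(S-\delta)$, and we apply Theorem \ref{mr_two} with $\delta$ small. For \eqref{eq_out}, take smooth sets with $\{\GG\geq S+\delta\}\subset K_1\subset\{\GG>S\}$ and $\{\GG\geq\eta+\delta\}\subset D_1\subset\{\GG>\eta\}$. Then $U_{K_1,D_1}\leq(S+\delta-\GG)/(S-\eta)$ on $D_1\setminus K_1$, and we conclude in the same way.

(a) By duality, $E_n(h)$ is the supremum of $\int h\,\dd\mu$ over signed measures $\mu$ on $K$ with $\|\mu\|\leq1$ that annihilate $\HH_n$. Such a measure has total mass zero. Let $T$ be a distribution supported in $\PP$, of order at most $n-d$, with $T(1)=0$. Then $G_XT\in\HH_n$, so $T(G_X\mu)=0$. After subtracting a constant from $G_X\mu$, we thus obtain a function $v$ with $-\Delta_{g_\om}v=\mu$ that is $O(|x-w|^{n-d})$ at every $w\in\PP$.

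We have $\|v\|_{\{\GG>\eta\}}\leq C_\eta$. Lemma \ref{lem_growth} and \eqref{eq_green} give, for small $\eta$ and large $S$,
\[\|v\|_{\{\GG>S\}}\leq C_\eta\,C_0^ne^{-(n-2d)S},\]
where $C_0$ depends on none of $n,\eta,S$. Fix $s<t$, and a cut-off $\chi$ supported in $\{\GG<t\}$ and equal to $1$ near $\{\GG\leq s\}$. Then
\[\Big|\int h\,\dd\mu\Big|=\Big|\int v\,\Delta_{g_\om}(\chi h)\,\dd\!\vol_{g_\om}\Big|\leq C\|v\|_{\{\GG\geq s\}}.\]
By \eqref{eq_out}, $\limsup E_n(h)^{1/n}\leq\exp\big(-(S-\log C_0)(\lambda-\eps)\big)$. We let successively $\eps\to0$, $S\to\infty$, $\eta\to0$ and $s\to t$.

(b) We claim that for all $s,\delta>0$ there is $C$ such that
\begin{equation}\label{eq_BWineq}
\|p\|_{\{\GG\leq s\}}\leq Ce^{n(s+\delta)}\|p\|_K\qquad(n\geq2,\ p\in\HH_n).
\end{equation}

\begin{proof}[Proof of the claim]
We may assume that $\|p\|_K=1$. Put $M(S)=\|p\|_{\{\GG<S\}}$. By Lemma \ref{lem_growth} with $k=-n$, there are $s_0$ and $C_0$ such that $M(S)\leq C_0^ne^{(n+d)S}M(s_0)$ for all $S>s_0$. By \eqref{eq_in}, $M(s_0)\leq CM(S)^\tau$ with $\tau=s_0/S+\eps$. Hence
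\[\log M(S)\leq\frac{n(S+\log C_0)}{1-\tau}+C,\]
where $C$ does not depend on $n$ or $p$. A second application of \eqref{eq_in} bounds $\log\|p\|_{\{\GG\leq s\}}$ by $(s/S+\eps)\log M(S)+C$. We take $S$ large and then $\eps$ small.
\end{proof}

Choose $h_n\in\HH_n$ with $\limsup\|h-h_n\|_K^{1/n}\leq e^{-t}$. By \eqref{eq_BWineq}, the series $\sum(h_{n+1}-h_n)$ converges uniformly on $\{\GG\leq s\}$ for every $s<t$. So $h_n$ converges on $\{\GG<t\}$ to a harmonic extension of $h$.
\end{proof}

\section{Identification of the weight}\label{sec_ident}

It remains to prove Proposition \ref{prop_ident}. The idea is to measure the failure of a Carleman estimate by a convex functional of the weight, and to show that the variations of this functional are asymptotically those of $\EE$. Adding an exact form to $\theta$, and adjusting $V$ and $V_0$, we may assume that $\dv\theta=0$.

Put $h=1/t$. For continuous real $\chi$, let $Q_\chi=t^2e^{-t\chi}P_t^{-1}e^{t\chi}$. By hypothesis we can choose $\delta=\delta_t\leq h$ with $\log(1/\delta)=o(t)$ and $\delta\|Q_V\|\leq1$. Denoting singular values by $s_j$, define
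\[F(\chi)=\sum_j\log^+\big(\delta\,s_j(Q_\chi)\big),\qquad N_\chi(s)=\#\{j:s_j(Q_\chi)\geq1/s\}.\]
Then $F\geq0$ and $F(V)=0$. We have $F(\chi)=\sup_{m\geq0}\log\|\wedge^m(\delta Q_\chi)\|$, so the three-lines theorem shows that \emph{$F$ is convex}. Adding $\eta$ to $\chi$ changes each $\log s_j$ by at most $2t\|\eta\|_\infty$. Therefore
\begin{equation}\label{eq_lip}
F(\chi)\leq F(\chi+\eta)+2t\|\eta\|_\infty N_\chi(\delta).
\end{equation}

For smooth $\chi$, write $a=\theta+\dd\chi$. The inverse of $Q_\chi$ is the semiclassical operator
\[P=-h^2\Delta-2h\,a\cdot\nabla-|a|^2-h\dv a+h^2q.\]
Its principal symbol is $p=p_1+ip_2$, with $p_1=|\xi|^2-|a|^2$ and $p_2=-2a\cdot\xi$. At each point of $Y$,
\begin{equation}\label{eq_vol}
\vol\{\xi:|p|\leq s\}\leq Cs^2(|a|^2+s)^{(d-4)/2}.
\end{equation}
We call $\chi$ \emph{generic} if it is smooth and the zeros of $a$ are nondegenerate. By Sard's theorem, generic functions are dense in $C^2(Y)$. We refer to \cite{Zw} for the semiclassical calculus used below.

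\begin{lemma}\label{lem_count}
Every generic function has a $C^2$-neighbourhood in which, for smooth $\chi$, $s\leq1$ and small $h$, we have $N_\chi(s)\leq Ct^d(s^2+h)$ with a uniform constant.
\end{lemma}

\begin{proof}
In such a neighbourhood $\int_Y|a|^{-1}$ is uniformly bounded. By \eqref{eq_vol}, the set $\{|p|\leq s\}\subset T^*Y$ has volume at most $Cs^2$ for bounded $s$.

Let $(u_j)$ be an orthonormal basis of the spectral subspace $\{P^*P\leq s^2\}$, whose dimension is $N_\chi(s)$. By ellipticity at infinity, the $u_j$ are bounded in the semiclassical space $H^2_h$. Localize with a quadratic partition of unity, and apply in each chart the Gaussian wave packet transform $\mathcal T$, which is an isometry into $L^2(\R^{2d})$. The coefficients of $p$ are Lipschitz, so $\mathcal TP-p\mathcal T=O(\sqrt h)$ from $H^2_h$ to $L^2$. Hence a fixed proportion of the mass of each $\mathcal Tu_j$ lies in $\{|p|\leq C(s+\sqrt h)\}$. Bessel's inequality gives $\sum_j|\mathcal Tu_j|^2\leq Ch^{-d}$ pointwise, and we integrate over this set.
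\end{proof}

\begin{lemma}\label{lem_szego}
There is $c_d>0$ such that, for generic $\chi_0,\chi_1$,
\[F(\chi_1)-F(\chi_0)=c_d\,t^d\big(\EE(\chi_1)-\EE(\chi_0)\big)+o(t^d).\]
\end{lemma}

\begin{proof}
Fix a smooth nonincreasing function $f_1$ on $[0,\infty)$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $0<\nu<1$ put
\[f(\lambda)=f_1(\lambda/\nu^2),\qquad \ell(\lambda)=\frac12\int_\lambda^\infty f(\mu)\frac{\dd\mu}\mu,\qquad F_\nu(\chi)=\tr\ell(P^*P).\]
For generic $\chi$ and large $t$, Lemma \ref{lem_count} gives
\begin{equation}\label{eq_smooth}
0\leq F_\nu(\chi)-F(\chi)\leq\int_\delta^\nu N_\chi(s)\frac{\dd s}s\leq Ct^d\big(\nu^2+h\log(1/\delta)\big).
\end{equation}
Note that $h\log(1/\delta)\to0$.

Let $\eta=\chi_1-\chi_0$, and let $\chi$ move along the segment $\chi_0+\tau\eta$. Then $\partial_\tau P=t(P\eta-\eta P)$. Since $\lambda\ell'(\lambda)=-f(\lambda)/2$, cyclicity of the trace gives the exact formula
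\[\partial_\tau F_\nu=-t\,\tr\big[\eta\,\big(f(P^*P)-f(PP^*)\big)\big].\]
The operators $P^*P$ and $PP^*$ have the same principal symbol $|p|^2$. Their difference is $h$ times an operator with principal symbol
\[2\{p_1,p_2\}=-8\big(\nabla a(\xi,\xi)+\nabla a(a,a)\big).\]
By the Helffer--Sj\"ostrand formula and the resolvent identity, $f(P^*P)-f(PP^*)$ is $h$ times a smoothing semiclassical operator with principal symbol $2f'(|p|^2)\{p_1,p_2\}$. Thus, uniformly in $\tau\in[0,1]$,
\begin{gather*}
\partial_\tau F_\nu=\frac{8t^d}{(2\pi)^d}\int_Y\eta\,I_\nu+O_\nu(t^{d-1}),\\
I_\nu(x)=\int_{T^*_xY}f'(|p|^2)\big(\nabla a(\xi,\xi)+\nabla a(a,a)\big)\,\dd\xi.
\end{gather*}

By \eqref{eq_vol}, $|I_\nu|\leq C(|a|^2+\nu)^{(d-2)/2}$. As $\nu\to0$, the function $f'(p_1^2+p_2^2)$ of $(p_1,p_2)\in\R^2$ tends to $-\pi$ times the Dirac mass at the origin. Where $a\neq0$, the zero set of $p$ is the sphere $\{\xi\perp a,\ |\xi|=|a|\}$, on which the Jacobian of $(p_1,p_2)$ is $4|a|^2$. On this sphere the average of $\nabla a(\xi,\xi)+\nabla a(a,a)$ is
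\[\frac{|a|^2\dv a+(d-2)\nabla a(a,a)}{d-1}=\frac{|a|^{4-d}}{d-1}\dv(|a|^{d-2}a).\]
Therefore $I_\nu\to-\frac{\pi|S^{d-2}|}{4(d-1)}\dv(|a|^{d-2}a)$ boundedly, including at the zeros of $a$. On the other hand,
\begin{equation}\label{eq_var}
\EE'(\chi)\eta=-d\int_Y\eta\,\dv(|a|^{d-2}a).
\end{equation}
We integrate in $\tau$, use \eqref{eq_smooth} at the two endpoints, and let $t\to\infty$ and then $\nu\to0$. This proves the lemma, with $c_d=|S^{d-2}|/\big(d(d-1)(2\pi)^{d-1}\big)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ident}]
Let $\chi,\chi'$ be generic, and let $V_\eps$ be smooth with $\|V-V_\eps\|_\infty\leq\eps$. For small $\tau>0$, the function $\chi_\tau=\chi+\tau(V_\eps-\chi)$ is generic and lies in the neighbourhood of $\chi$ given by Lemma \ref{lem_count}. So $N_{\chi_\tau}(\delta)\leq C_\chi t^{d-1}$, where $C_\chi$ does not depend on $\eps$ or $\tau$. By \eqref{eq_lip}, convexity and $F(V)=0$,
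\[F(\chi_\tau)\leq F\big(\chi+\tau(V-\chi)\big)+2C_\chi\tau\eps t^d\leq(1-\tau)F(\chi)+2C_\chi\tau\eps t^d.\]
As $F(\chi')\geq0$, it follows that
\[F(\chi_\tau)-F(\chi)\leq-\tau\big(F(\chi)-F(\chi')\big)+2C_\chi\tau\eps t^d.\]
Divide by $\tau t^d$, apply Lemma \ref{lem_szego}, and let $t\to\infty$, $\tau\to0$ and $\eps\to0$, in this order. Taking the infimum over $\chi'$, we obtain
\begin{equation}\label{eq_minty}
\EE(\chi)+\EE'(\chi)(V-\chi)\leq\EE(V_0),
\end{equation}
where $\EE'(\chi)$ acts on continuous functions by \eqref{eq_var}. By density, \eqref{eq_minty} holds for all $\chi\in C^2(Y)$.

We do not yet know that $V$ has finite energy, so we apply \eqref{eq_minty} to $\chi=(1-s\Delta)^{-1}V$ with $s>0$. This function is $C^2$ because $V$ is H\"older continuous, and it tends uniformly to $V$ as $s\to0$. Since $\dv\theta=0$, we have $V-\chi=-s\dv a$. Put $b=|a|^{d-2}a$. Integration by parts gives
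\[\EE'(\chi)(V-\chi)=sd\int_Y\dv b\,\dv a=sd\int_Y\nabla_ib_j\nabla_ja_i+\operatorname{Ric}(a,b).\]
The tensor $\nabla a$ is symmetric, so
\[\nabla_ib_j\nabla_ja_i=|a|^{d-2}|\nabla a|^2+(d-2)|a|^{d-4}|\nabla_aa|^2\geq0.\]
Thus $\EE'(\chi)(V-\chi)\geq-Cs\,\EE(\chi)$, and \eqref{eq_minty} yields $(1-Cs)\,\EE(\chi)\leq\EE(V_0)$. Letting $s\to0$, we conclude that $V\in W^{1,d}(Y)$ and $\EE(V)\leq\EE(V_0)$. By strict convexity, $V-V_0$ is constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, The stability for the Cauchy problem for elliptic equations, \emph{Inverse Problems} 25 (2009), 123004.

\bibitem{An} V. Andrievskii, Uniform harmonic approximation on compact sets in $\R^k$, $k\geq3$, \emph{SIAM J. Math. Anal.} 24 (1993).

\bibitem{BL} T. Bagby and N. Levenberg, Bernstein theorems for harmonic functions, in \emph{Methods of Approximation Theory in Complex Analysis and Mathematical Physics}, Lecture Notes in Math. 1550, Springer, 1993.

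\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR-Izv.} 7 (1973).

\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, M. Salo and G. Uhlmann, Limiting Carleman weights and anisotropic inverse problems, \emph{Invent. Math.} 178 (2009).

\bibitem{Do} J. Doyle, Analysis of feedback systems with structured uncertainties, \emph{IEE Proc. D} 129 (1982).

\bibitem{DS} N. Dunford and J. T. Schwartz, \emph{Linear Operators, Part II}, Interscience, 1963.

\bibitem{HS} M. Hager and J. Sj\"ostrand, Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators, \emph{Math. Ann.} 342 (2008).

\bibitem{HN} N. Hatano and D. R. Nelson, Localization transitions in non-Hermitian quantum mechanics, \emph{Phys. Rev. Lett.} 77 (1996).

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

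\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{KSU} C. Kenig, J. Sj\"ostrand and G. Uhlmann, The Calder\'on problem with partial data, \emph{Ann. of Math.} 165 (2007).

\bibitem{Le} N. Levenberg, Approximation in $\C^N$, \emph{Surv. Approx. Theory} 2 (2006), 92--140.

\bibitem{Lv} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, American Mathematical Society, 1964.

\bibitem{LS} T. Liimatainen and M. Salo, Nowhere conformally homogeneous manifolds and limiting Carleman weights, \emph{Inverse Probl. Imaging} 6 (2012).

\bibitem{LM} A. Logunov and E. Malinnikova, Quantitative propagation of smallness for solutions of elliptic equations, in \emph{Proceedings of the ICM, Rio de Janeiro 2018}, Vol.~III.

\bibitem{NO} M. Nahon and \'E. Oudet, Computation of harmonic functions on higher genus surfaces, arXiv:2410.06763.

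\bibitem{RS} A. R\"uland and M. Salo, Quantitative Runge approximation and inverse problems, \emph{Int. Math. Res. Not.} (2019).

\bibitem{Ru} S. M. Rump, Theorems of Perron--Frobenius type for matrices without sign restrictions, \emph{Linear Algebra Appl.} 266 (1997).

\bibitem{Sj} J. Sj\"ostrand, Eigenvalue distribution for non-self-adjoint operators on compact manifolds with small multiplicative random perturbations, \emph{Ann. Fac. Sci. Toulouse Math.} 19 (2010).

\bibitem{Wa} J. L. Walsh, The approximation of harmonic functions by harmonic polynomials and by harmonic rational functions, \emph{Bull. Amer. Math. Soc.} 35 (1929).

\bibitem{Za} V. Zahariuta, Spaces of harmonic functions, in \emph{Functional Analysis (Essen, 1991)}, Dekker, 1994.

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
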